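\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\sA}{\mathscr{A}}
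\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Abs}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\Inner}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\title{Infinitely many associative submanifolds\\ in Joyce's generalised Kummer constructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Dwivedi, Platt, and Walpuski found finitely many associative submanifolds in certain symmetric instances of Joyce's generalised Kummer construction.
This article proves that each of these $G_2$--manifolds contains infinitely many.
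Without any symmetry, the same holds after an arbitrarily small deformation of the torsion-free $G_2$--structure.
The associatives arise as closed orbits of a volume-preserving flow on a $3$--manifold.
The method also yields closed manifolds with holonomy $G_2$ in which connected embedded associatives represent infinitely many homology classes.
\end{abstract}

\section{Introduction}

A torsion-free $G_2$--structure $\phi$ on a closed $7$--manifold $Y$ determines two cohomology classes,
\[
  [\phi]\in\rH^3(Y,\R) \quad\text{and}\quad [\psi]\in\rH^4(Y,\R) \quad\text{with}\quad \psi:=*_\phi\phi.
\]
Either one is a local coordinate on the Teichm\"uller space of such structures.
They bear on a closed associative submanifold $P$ in different ways:
\begin{enumerate}
\item $[\phi]$ determines its size: $\vol(P)=\Inner{[\phi],[P]}$.
\item $[\psi]$ affects its existence: $P$ is a zero of the closed $1$--form $\nu\mapsto\int_P i_\nu\psi$ on the space of $3$--dimensional submanifolds, and the periods of this form are periods of $[\psi]$.
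\end{enumerate}
The first fact underlies the proposal of Halverson and Morrison \cite{HM} that shrinking associatives detect part of the boundary of Teichm\"uller space.
The second is central to the attempts to count associatives \cite{Joy16}.
In that context it is natural to ask whether a single $G_2$--manifold can contain infinitely many of them.

Dwivedi, Platt, and Walpuski \cite{DPW} constructed shrinking associatives in the $G_2$--manifolds $(Y_t,\phi_t)$ of Joyce's generalised Kummer construction.
They start from a holomorphic sphere $\Sigma$ in one of the ALE spaces used in the resolution, and from a $T^2$--family of associatives $S^1\times\Sigma$ in the local model.
Assuming a symmetry, they prove that $\Sigma$ contributes at least two, three, or four associatives to $(Y_t,\phi_t)$, depending on the symmetry \cite[Propositions 4.1 and 4.8]{DPW}.
The present article establishes the following.
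\begin{enumerate}
\item In all of these cases, and for every sufficiently small $t$, the sphere $\Sigma$ contributes \emph{infinitely many} closed associatives to $(Y_t,\phi_t)$. The lower bounds of \cite{DPW} on the number of shrinking ones are recovered (Theorem~\ref{Thm_Kummer}).
\item For \emph{arbitrary} resolution data, a dense set of torsion-free $G_2$--structures near $\phi_t$ admits infinitely many closed associatives (Theorem~\ref{Thm_Kummer}).
\item There are closed simply connected manifolds with holonomy $G_2$ which contain infinitely many pairwise disjoint embedded associatives $S^1\times S^2$ whose volumes tend to infinity (Theorem~\ref{Thm_TCS}). These are twisted connected sums.
\end{enumerate}

The idea is to postpone asking that the associatives be closed.
The non-compact associatives $\R\times\Sigma$ of the model \emph{all} survive a small perturbation of the $G_2$--structure, and they become the orbits of a flow on a closed $3$--manifold.
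Since $\rd\psi=0$, this flow preserves a volume, and its mean direction is determined by $[\psi]$.
If this direction is rational, then theorems on area-preserving surface homeomorphisms supply infinitely many closed orbits.
No estimate in the reduction depends on the length of an orbit.
As a by-product, Joyce's original $C^0$ estimate suffices, whereas \cite{DPW} requires the sharper one due to Platt \cite{Pla}.

\begin{remark}
Here is how this relates to earlier work.
\begin{enumerate}
\item Closed associatives have been obtained as fixed-point sets by Joyce \cite[\S12.6]{Joy00}, and in twisted connected sums by Corti, Haskins, Nordstr\"om, and Pacini \cite{CHNP} and by Bera \cite{Ber}. Gutwein \cite{Gut} proved a coassociative analogue of \cite{DPW}.
\item Braun et al.\ \cite{Bra} predict infinitely many associatives in certain twisted connected sums. Acharya, Braun, Svanes, and Valandro \cite{ABSV} found infinitely many in certain $G_2$--\emph{orbifolds}. To my knowledge, Theorem~\ref{Thm_TCS} gives the first closed manifolds with holonomy $G_2$ for which connected embedded associatives are proved to represent infinitely many homology classes. These associatives are not the ones predicted in \cite{Bra}.
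\item The picture of associatives as families of holomorphic spheres over flow lines is due to Donaldson \cite[\S4.2]{Don} and Donaldson and Scaduto \cite{DS}, who propose it in an adiabatic limit. Li \cite{Li} proves a partial converse. Here the correspondence is exact and holds for a fixed $G_2$--structure.
\item Section~\ref{Sec_Reduction} is a centre manifold reduction for an elliptic equation on a cylinder. This technique is due to Kirchg\"assner \cite{Kir} and Mielke \cite{Mie88}, and the inheritance of a Hamiltonian structure by such reductions is the subject of \cite{Mie91}. The role of the periods of $\psi$, and the use of symmetry to control them, are taken from \cite{DPW}. The results on surface dynamics are quoted in Theorem~\ref{Thm_Dynamics}.
\end{enumerate}
\end{remark}

\section{Joyce's generalised Kummer construction}

Only a few features of the construction matter in this article. They concern the following spaces.

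\begin{example}[model spaces]\label{Ex_Model}\leavevmode
\begin{enumerate}
\item If $(Z,\omega,\Omega)$ is a Calabi--Yau $3$--fold, then $\R\times Z$ carries the torsion-free $G_2$--structure
\[
  \phi_0=\rd s\wedge\omega+\Re\Omega \quad\text{with}\quad \psi_0=\tfrac12\omega\wedge\omega-\rd s\wedge\Im\Omega.
\]
\item If $(X,\omega_1,\omega_2,\omega_3)$ is a hyperk\"ahler $4$--manifold, then $\R^3\times X$ carries the torsion-free $G_2$--structure
\[
  \phi_0=\rd x_1\wedge\rd x_2\wedge\rd x_3-\sum_{i=1}^3\rd x_i\wedge\omega_i.
\]
Every unit vector $\hat\xi\in\R^3$ exhibits this as an instance of (1), with $s=\Inner{\hat\xi,\cdot}$ and $Z=\hat\xi^\perp\times X$.
An embedded sphere $\Sigma\subset X$ is \textbf{$\hat\xi$--holomorphic} if $\{0\}\times\Sigma$ is a complex curve in $Z$.
\end{enumerate}
\end{example}

\begin{remark}\label{Rmk_Spheres}
By Kronheimer's classification \cite{Kro}, every non-flat ALE hyperk\"ahler $4$--manifold $X$ contains a $\hat\xi$--holomorphic sphere for some $\hat\xi$; see also \cite[\S2]{DPW}.
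There are only finitely many pairs $(\Sigma,\hat\xi)$. Indeed, $[\Sigma]$ has square $-2$ in the negative definite lattice $\rH_2(X,\Z)$, and it determines the pair.
\end{remark}

Let $Y_0$ be a closed flat $G_2$--orbifold with \textbf{resolution data} in the sense of \cite[\S2]{DPW}.
These assign to each component $\star$ of the singular set a non-flat ALE hyperk\"ahler $4$--manifold $X_\star$ and a Bieberbach group $G_\star<\SO(3)\ltimes\R^3$.
The group acts on $(\R^3\times X_\star,\phi_0)$ by automorphisms
\[
  g(x,y)=(R_gx+b_g,\rho(g)y).
\]
For $t>0$ and $G<G_\star$, denote by $G^t$ the same group acting with $t^{-1}b_g$ in place of $b_g$.
Gluing produces closed $7$--manifolds $Y_t$ with closed $G_2$--structures $\tilde\phi_t$.
By construction:
\begin{equation}\label{Eq_Core}
\parbox{0.86\textwidth}{If $X'\subset X_\star$ is open, relatively compact, and $\rho(G_\star)$--invariant, and $t\ll1$, then there is an open embedding $(\R^3\times X')/G_\star^t\hookrightarrow Y_t$ which pulls $t^{-3}\tilde\phi_t$ back to $\phi_0$.}
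\end{equation}

\begin{theorem}[{Joyce \cite[Theorem 11.6.1]{Joy00}; see also \cite[\S2]{DPW}}]\label{Thm_Joyce}
For $t\ll1$ there is a torsion-free $G_2$--structure $\phi_t$ on $Y_t$ such that $\Abs{\phi_t-\tilde\phi_t}_{C^0}\to0$ as $t\to0$.
The norm is that of the metric of $\tilde\phi_t$.
\end{theorem}

If the resolution data are equivariant under a group of automorphisms of $Y_0$, then this group acts on $Y_t$ and preserves $\phi_t$ \cite[\S2]{DPW}.

The following well-known fact makes it possible to adjust $[\psi]$.

\begin{prop}\label{Prop_Dense}
Let $\phi$ be a torsion-free $G_2$--structure on a closed manifold $Y$ and let $D\subset\rH^4(Y,\R)$ be dense.
Then $\phi$ is a $C^\infty$ limit of torsion-free $G_2$--structures with $[\psi]\in D$.
\end{prop}

\begin{proof}
By \cite[Theorem 10.4.4]{Joy00}, $\phi$ lies in a smooth family of torsion-free $G_2$--structures whose tangent space at $\phi$ is the space of harmonic $3$--forms.
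The derivative of $\phi\mapsto\psi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$, which maps harmonic $3$--forms isomorphically to harmonic $4$--forms.
Hence $[\psi]$ is a local coordinate on this family.
\end{proof}

\section{Reducing the associative equation to a flow}\label{Sec_Reduction}

The following setting covers both applications.

\begin{situation}\label{Sit_Ruled}
Let $Z$ be a Calabi--Yau $3$--fold and let $E\subset Z$ be a complex surface which is a holomorphic $\C P^1$--bundle $\pi\colon E\to C$.
Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $C$ is closed and connected. In this case $\sG$ denotes the group of translations of $\R\times Z$ in $s$.
\item[(b)] $Z=\hat\xi^\perp\times X$, $E=\hat\xi^\perp\times\Sigma$, and $C=\hat\xi^\perp$, with $\Sigma$ a $\hat\xi$--holomorphic sphere. In this case $\sG$ denotes the group of automorphisms $(x,y)\mapsto(Rx+b,f(y))$ of $(\R^3\times X,\phi_0)$ with $R\hat\xi=\hat\xi$ and $f(\Sigma)=\Sigma$.
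\end{itemize}
In either case $\sG$ preserves $\rd s$, $\omega$, and $\Omega$, and it acts on $\R\times E$ and $\R\times C$.
The projection $\R\times E\to\R\times C$ is also called $\pi$.
Denote by $\sA$ the common area of its fibres.
Let $U\subset Z$ be a tubular neighbourhood of $E$ of small constant radius.
\end{situation}

The submanifolds $\R\times\pi^{-1}(z)$, with $z\in C$, are $\phi_0$--associative.
They are the preimages of the orbits of $\partial_s$.
The next result says that this picture is stable.

\begin{prop}\label{Prop_Reduction}
In Situation~\ref{Sit_Ruled}, for every $\theta>0$ there is an $\epsilon>0$ such that the following holds.
Let $\phi$ be a torsion-free $G_2$--structure on $\R\times U$ with $\Abs{\phi-\phi_0}_{C^0}\le\epsilon$.
Then there are a Lipschitz vector field $v$ on $\R\times C$ and an injective Lipschitz map $\Xi\colon\R\times E\to\R\times U$ with these properties:
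\begin{enumerate}
\item $\rd s(v)=1$, $\abs{v-\partial_s}\le\theta$, and $\Xi$ moves points by at most $\theta$.
\item For every orbit $\gamma$ of $v$, $\Xi$ restricts to an immersion of $\pi^{-1}(\gamma)$ whose image is a smooth $\phi$--associative submanifold. The part over an $s$--interval of length $L$ has volume between $\frac12\sA L$ and $2\sA L$.
\item The fibre integral $\sigma:=\pi_*(\Xi^*\psi)$, a $2$--form on $\R\times C$ of class $L^\infty$, satisfies $i_v\sigma=0$. The form $\rd s\wedge\sigma$ is bounded above and below by positive multiples of the volume form.
\item $v$ and $\Xi$ are equivariant under every element of $\sG$ which preserves $\phi$.
\end{enumerate}
\end{prop}

No periodicity of $\phi$ is assumed. In particular, $\epsilon$ does not depend on any quotient taken later.
The proof occupies the rest of this section.
The first step is to improve the $C^0$ bound by a diffeomorphism, without losing any symmetry.

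\begin{lemma}\label{Lem_Gauge}
Let $U'$ be the tubular neighbourhood of $E$ of half the radius of $U$.
For every $\eta>0$ there is an $\epsilon>0$ such that the following holds.
If $\phi$ is torsion-free on $\R\times U$ and $\Abs{\phi-\phi_0}_{C^0}\le\epsilon$, then there is an open embedding $\jmath\colon\R\times U'\to\R\times U$ which moves points by at most $\eta$, satisfies $\Abs{\jmath^*\phi-\phi_0}_{C^3}\le\eta$, and commutes with every element of $\sG$ preserving $\phi$.
\end{lemma}

\begin{proof}
Denote the metrics of $\phi$ and $\phi_0$ by $g$ and $g_0$. Balls are taken with respect to $g_0$.
Choose $\chi\in C^\infty(\R,[0,1])$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.
For small $\varrho>0$, let $m_\phi(y)$ be the $g_0$--centre of mass \cite{Kar} of the measure $\chi(d_g(y,\cdot)^2/\varrho^2)\,\vol_{g_0}$.
That is, $m_\phi(y)$ is the unique zero near $y$, which is non-degenerate, of the vector field
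\[
  z\mapsto\int\chi\bigl(d_g(y,y')^2/\varrho^2\bigr)\exp_z^{-1}(y')\,\vol_{g_0}(y').
\]
Set $m_0:=m_{\phi_0}$. In Euclidean space $m_0$ would be the identity.
By rescaling, if $\varrho$ is small, then $m_0$ is $C^1$--close to the identity at scale $\varrho$ on every ball of radius $100\varrho$ centred in $\R\times U'$, and embeds this ball.
Fix such a $\varrho$, much smaller than the convexity radius and the radius of $U'$.

I claim that, for small $\epsilon$, every $y\in\R\times U'$ has a unique $\jmath(y)\in B_{10\varrho}(y)$ with $m_\phi(\jmath(y))=m_0(y)$, and that $\jmath$ is a local diffeomorphism satisfying the asserted estimates.
If not, then there are torsion-free $\phi_n$ converging to $\phi_0$ in $C^0$ and points $y_n$ at which the claim fails.
After applying translations in $\sG$ and passing to a subsequence, $y_n\to y$.

The metrics $g_n$ are Ricci-flat and their small balls have almost Euclidean volume.
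By \cite[Theorem 3.2]{And}, their harmonic radii are bounded below.
By elliptic regularity, a subsequence converges smoothly in the sense of Cheeger and Gromov.
Since the identity maps are almost isometries, the limit is $g_0$.
Therefore, there are open embeddings $\iota_n$ of $B_{100\varrho}(y)$ with $\iota_n\to\id$ uniformly and $\iota_n^*g_n\to g_0$ in $C^\infty$.

The forms $\iota_n^*\phi_n$ are parallel for $\iota_n^*g_n$ and have constant norm, so a subsequence converges in $C^\infty$.
The maps $\iota_n$ are uniformly Lipschitz. Hence $\iota_n^*(\phi_n-\phi_0)\to0$ uniformly and, by the weak continuity of Jacobian minors, $\iota_n^*\phi_0\to\phi_0$ as distributions.
Thus $\iota_n^*\phi_n\to\phi_0$ in $C^\infty$.

The functions $\chi(d_{g_n}(\iota_n(z),y')^2/\varrho^2)$ converge to $\chi(d_{g_0}(z,y')^2/\varrho^2)$ uniformly, together with all their derivatives in $z$.
Consequently, $k_n:=m_{\phi_n}\circ\iota_n\to m_0$ in $C^\infty$ on $B_{50\varrho}(y)$.
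For large $n$, therefore, $\jmath_n$ is well defined near $y$ and equals $\iota_n\circ k_n^{-1}\circ m_0$.
It follows that $\jmath_n\to\id$ uniformly and $\jmath_n^*\phi_n\to\phi_0$ in $C^\infty$ near $y$.
This contradiction proves the claim.

If $\jmath(y)=\jmath(y')$, then $m_0(y)=m_0(y')$ and $d_{g_0}(y,y')\le20\varrho$; hence $y=y'$.
Equivariance holds because $\jmath$ is defined in terms of $g$ and $g_0$ alone.
\end{proof}

The next task is to parametrise the spheres close to the fibres of $\pi$.

\begin{definition}\label{Def_Frames}
Choose a conformal metric on $C$ and a smooth family of conformal round metrics of radius one on the fibres $\Sigma_z:=\pi^{-1}(z)$.
Denote by $Q\to C$ the bundle of pairs $q=(\iota,e)$ of an orientation-preserving isometry $\iota\colon S^2\to\Sigma_z$ and a unit vector $e\in T_zC$.
It is a principal bundle with structure group $K:=\SO(3)\times\mathrm{U}(1)$.
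Choose a connection on $Q$. For $a\in\C$, denote by $H_q(a)\in T_qQ$ the horizontal lift of $ae$.

In case (b), use the Euclidean metric, a single round metric on $\Sigma$ invariant under the compact group of all $f$ which occur in $\sG$, and the product connection on $Q=\R^2\times K$.
In both cases $\sG$ then acts on $\R\times Q$ and preserves $H$.

The normal bundle $N\Sigma_z$ is the orthogonal sum of $TE\cap T\Sigma_z^\perp$ and $TE^\perp$.
The first summand is identified with $T_zC$ by $\rd\pi$, and the second with $T^*\Sigma_z\otimes_\C T_z^*C$ by $\Omega$.
Hence every $q\in Q$ over $z$ determines an isomorphism from
\[
  V:=\underline\C\oplus T^*S^2\to S^2
\]
to $N\Sigma_z$.
Denote by $\Phi_q$ its composition with the normal exponential map, defined on a small disc bundle in $V$.
The group $K$ acts on $V$, with $\Phi_{qk}=\Phi_q\circ k$. Moreover, $\Phi_{gq}=g\circ\Phi_q$ for $g\in\sG$.
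\end{definition}

Regard $a\in\C$ as the constant section $(a,0)$ of $V$.
Denote by $\Pi\colon\Gamma(V)\to\C$ the mean value of the first component.
Fix $\alpha\in(0,1)$ and set
\[
  \sX:=C^{1,\alpha}(\R,\C)\oplus\{u\in C^{2,\alpha}(\R\times S^2,V):\Pi u(s,\cdot)=0\text{ for all }s\},
  \qquad
  \sY:=C^{1,\alpha}(\R\times S^2,V).
\]
These carry the usual uniform H\"older norms $\Abs{\cdot}$, which are invariant under $K$ and under translations.
Given $(s_0,q_0)\in\R\times Q$, a small $w=(a,u)\in\sX$ determines a path $q$ in $Q$ and an embedded cylinder $P$ by
\begin{equation}\label{Eq_Cylinder}
  q'=H_q(a),\qquad q(s_0)=q_0,\qquad P(s,x):=\bigl(s,\Phi_{q(s)}(u(s,x))\bigr).
\end{equation}
If $\phi$ is close to $\phi_0$, then $P$ is $\phi$--associative if and only if
\begin{equation}\label{Eq_Associative}
  \psi\bigl(\rd\Phi_{q(s)}(\nu),\partial_sP,\partial_1P,\partial_2P\bigr)=0\quad\text{for all }(s,x)\text{ and }\nu\in V_x.
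\end{equation}
Here $\partial_1,\partial_2$ is a positive orthonormal basis of $T_xS^2$, and $\nu$ is regarded as a vertical tangent vector at $u(s,x)$.
The left-hand side is a smooth function of $s$, $x$, $q(s)$, $a(s)$, $u(s,x)$, and $\nabla u(s,x)$, and it is linear in $\psi$.
For $\psi=\psi_0$ it vanishes at $w=0$, whatever $q$ is.

Its linearisation in $(a,u,\nabla u)$ at $w=0$, for $\psi=\psi_0$ and fixed $q$, is as follows; cf.~\cite[\S5]{McL} and \cite[\S3]{DPW}.
The derivative of $q\mapsto\Phi_q(0_x)$ along $H_q(a)$ is tangent to $E$ and projects to $ae$. Its normal component is therefore the constant section $a$.
Thus, after integration over $\Sigma_z$, the term $\frac12\omega\wedge\omega$ contributes $\int_{\Sigma_z}\omega(\nu,a+\partial_su)\,\omega$.
The term $\rd s\wedge\Im\Omega$ contributes a non-zero constant multiple of $\Im\int_{\Sigma_z}\Omega(\nu,\bar\partial u)$, with $\Omega$ regarded as a non-degenerate holomorphic skew pairing $N\Sigma_z\otimes N\Sigma_z\to K_{\Sigma_z}$.
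The last integral is complex bilinear in $(\nu,u)$ and, by Stokes' theorem, symmetric.
Consequently, after composition with a bundle isomorphism depending smoothly on $q$, equation \eqref{Eq_Associative} reads
\begin{equation}\label{Eq_F}
  \sF(q,w):=\sL_qw+\sN(q,w)=0\quad\text{with}\quad\sL_qw:=a+\partial_su+A_qu.
\end{equation}
Here $A_q$ is a first-order operator on $S^2$ which is self-adjoint for the $L^2$ inner product induced by $Z$.
The operator $\partial_s+A_q$ is of Dirac type and $\ker A_q=\rH^0(\Sigma_z,N\Sigma_z)$.
Since $N\Sigma_z$ is an extension of $\mathcal O(-2)$ by the trivial normal bundle of $\Sigma_z$ in $E$,
\[
  \ker A_q=\C\quad\text{for every }q\in Q.
\]
The remainder is $\sN=\sN_0+\sN_1$. The term $\sN_0$ is independent of $\phi$ and vanishes to second order at $w=0$ for every $q$. The term $\sN_1$ is linear in $\psi-\psi_0$.

Embed $Q$ in a Euclidean space, as $\R^2$ times a compact submanifold in case (b).
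Using a tubular retraction and a cut-off function, extend $H_q$ and the coefficients of $\sL_q$ and $\sN$ to all $q$ in that space.
This can be done with bounded derivatives, because in case (b) everything except $\psi$ is invariant under $\R^2$.
For $\delta>0$ set
\[
  \Abs{w}_\delta:=\Abs{w/\cosh(\delta(s-s_0))}.
\]
For $\delta\le1$ this is uniformly equivalent to the supremum over $s$ of the norm on $[s-1,s+1]$ divided by $\cosh(\delta(s-s_0))$.

\begin{lemma}\label{Lem_Linear}
There are $\kappa,\delta,c>0$ such that, for every path $q\colon\R\to Q$ with $\abs{q'},\abs{q''}\le\kappa$, the operator $\sL_q\colon\sX\to\sY$ is invertible and
\[
  \Abs{w}\le c\Abs{\sL_qw}\quad\text{and}\quad\Abs{w}_\delta\le c\Abs{\sL_qw}_\delta
  \quad\text{for all }w\in\sX\text{ and }s_0\in\R.
\]
\end{lemma}

\begin{proof}
Suppose first that $q$ is constant. Denote by $\Pi_q$ the $L^2$ orthogonal projection onto $\ker A_q$.
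The operators $A_q$ form a compact family with kernels of constant dimension, so their non-zero eigenvalues are bounded away from zero.
Let $f\in\sY$.
By expansion in eigensections, there is a unique solution of
\[
  (\partial_s+A_q)u_1=(1-\Pi_q)f,\qquad\Pi_qu_1=0
\]
with $\sup_s\Abs{u_1(s,\cdot)}_{L^2}<\infty$, and this supremum is at most $c\Abs f$.
Interior Schauder estimates give $\Abs{u_1}_{C^{2,\alpha}}\le c\Abs f$.
Then $u:=u_1-\Pi u_1$ and $a:=\Pi_qf+\partial_s\Pi u_1$ solve $\sL_q(a,u)=f$.
If $\sL_q(a,u)=0$, then $(1-\Pi_q)u=0$ by uniqueness; hence $u=\Pi u=0$ and $a=0$.
Therefore, $\sL_q$ is invertible, uniformly in $q$.

In general, choose $\chi\in C^\infty(\R)$ supported in $[-1,1]$ with $\sum_{j\in\Z}\chi(\cdot-j)^2=1$.
For $\ell\ge1$ set $\chi_j(s):=\chi(s/\ell-j)$ and
\[
  \sP f:=\sum_{j\in\Z}\chi_j\,\sL_{q(j\ell)}^{-1}(\chi_jf).
\]
Multiplication by functions of $s$ preserves $\sX$.
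The commutator of $\sL_q$ with $\chi_j$ has norm $O(\ell^{-1})$.
On the support of $\chi_j$, the coefficients of $\sL_q-\sL_{q(j\ell)}$ are $O(\ell\kappa)$ in $C^{1,\alpha}$.
Hence $\sL_q\sP-1$ and $\sP\sL_q-1$ have norm $O(\ell^{-1}+\ell\kappa)$.
Choosing $\ell$ large and then $\kappa$ small proves invertibility and the first estimate.

Conjugation by $\cosh(\delta(s-s_0))$ changes $\sL_q$ by $(a,u)\mapsto\delta\tanh(\delta(s-s_0))u$, which has norm $O(\delta)$.
For small $\delta$ the second estimate therefore follows from the first.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Reduction}]
By Lemma~\ref{Lem_Gauge}, it suffices to treat $\jmath^*\phi$ and to compose the resulting $\Xi$ with $\jmath$.
Thus assume that $\Abs{\phi-\phi_0}_{C^3}\le\eta$ on $\R\times U'$, with $\eta$ as small as desired.
Fix $\delta$ as in Lemma~\ref{Lem_Linear}.
Below, $c$ denotes constants depending only on Situation~\ref{Sit_Ruled} and the choices made above.

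\medskip\noindent\emph{Step 1. Estimates.}
Let $r>0$ be small and let $B_r\subset\sX$ be the closed ball of radius $r$ for $\Abs{\cdot}$.
It is complete with respect to $\Abs{\cdot}_\delta$.
Let $w,\tilde w\in B_r$, and let $q,\tilde q$ be the paths given by \eqref{Eq_Cylinder} with initial values $q_0,\tilde q_0$ at $s_0$.
Their first and second derivatives are $O(r)$, so Lemma~\ref{Lem_Linear} applies to them.
Moreover,
\[
  \abs{(q-\tilde q)'}\le cr\abs{q-\tilde q}+c\abs{a-\tilde a}.
\]
If $cr\le\delta/2$, then Gr\"onwall's inequality bounds $\abs{q-\tilde q}/\cosh(\delta(s-s_0))$, and the differential equation bounds the derivatives.
In the weighted $C^{1,\alpha}$ norm this gives
\begin{equation}\label{Eq_Paths}
  \Abs{q-\tilde q}_\delta\le c\bigl(\abs{q_0-\tilde q_0}+\Abs{w-\tilde w}_\delta\bigr).
\end{equation}

The function defining $\sN_1$ is $O(\eta)$ in $C^3$, and $\sN_0$ vanishes to second order at $w=0$.
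Therefore,
\begin{equation}\label{Eq_N0}
  \Abs{\sN(q,w)}\le c(\eta+r^2).
\end{equation}
For the same reason, the first derivatives of the function defining $\sN$ with respect to $(q,a,u,\nabla u)$ are $O(\eta+r)$ in $C^{1,\alpha}$ along every convex combination of $(q,w)$ and $(\tilde q,\tilde w)$.
The fundamental theorem of calculus, applied on each interval $[s-1,s+1]$, and \eqref{Eq_Paths} yield, for every $\hat w\in B_r$,
\begin{equation}\label{Eq_N1}
  \Abs{\sN(q,w)-\sN(\tilde q,\tilde w)}_\delta+\Abs{(\sL_q-\sL_{\tilde q})\hat w}_\delta
  \le c(\eta+r)\bigl(\abs{q_0-\tilde q_0}+\Abs{w-\tilde w}_\delta\bigr).
\end{equation}

\medskip\noindent\emph{Step 2. Solving \eqref{Eq_F}.}
Define $T_{q_0}(w):=-\sL_q^{-1}\sN(q,w)$, with $q$ determined by $w$ and $(s_0,q_0)$.
By \eqref{Eq_N0} and Lemma~\ref{Lem_Linear}, $T_{q_0}$ maps $B_r$ to itself if $r=c_1\eta$ for a suitable constant $c_1\ge1$ and $\eta$ is small.
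Fix this $r$.
Since
\[
  \sL_q\bigl(T_{q_0}w-T_{\tilde q_0}\tilde w\bigr)
  =\sN(\tilde q,\tilde w)-\sN(q,w)-(\sL_q-\sL_{\tilde q})T_{\tilde q_0}\tilde w,
\]
Lemma~\ref{Lem_Linear} and \eqref{Eq_N1} imply
\[
  \Abs{T_{q_0}w-T_{\tilde q_0}\tilde w}_\delta\le cr\bigl(\abs{q_0-\tilde q_0}+\Abs{w-\tilde w}_\delta\bigr).
\]
For small $\eta$, therefore, \eqref{Eq_F} has a unique solution $w[s_0,q_0]\in B_r$ with $q(s_0)=q_0$, and
\begin{equation}\label{Eq_Lipschitz}
  \Abs{w[s_0,q_0]-w[s_0,\tilde q_0]}_\delta\le cr\abs{q_0-\tilde q_0}.
\end{equation}

\medskip\noindent\emph{Step 3. The flow.}
Write $w[s_0,q_0]=(a,u)$ and define $\ba(s_0,q_0):=a(s_0)$ and $\bu(s_0,q_0,x):=u(s_0,x)$.
Neither \eqref{Eq_F} nor $B_r$ refers to $s_0$.
By uniqueness, $w[s,q(s)]=w[s_0,q_0]$ for every $s$; that is,
\begin{equation}\label{Eq_Cocycle}
  a(s)=\ba(s,q(s))\quad\text{and}\quad u(s,x)=\bu(s,q(s),x).
\end{equation}
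The functions $\ba$ and $\bu$ are $O(r)$ and have Lipschitz constant $O(r)$.
In $q$ this follows from \eqref{Eq_Lipschitz}, and in $x$ from $\Abs{w}\le r$.
In $s$ it follows from these two bounds and \eqref{Eq_Cocycle}.

The group $K$ maps solutions in $B_r$ to solutions in $B_r$, and so does every element of $\sG$ which preserves $\phi$.
By uniqueness, $\ba$ and $\bu$ are equivariant.
Therefore,
\[
  v(s,z):=\partial_s+\ba(s,q)e
  \quad\text{and}\quad
  \Xi\bigl(s,\Phi_q(0_x)\bigr):=\bigl(s,\Phi_q(\bu(s,q,x))\bigr)
\]
do not depend on the choice of $q=(\iota,e)$ over $z$, and they satisfy (1) and (4).

In uniform local charts, $\Xi$ differs from the inclusion by $O(r)$ in the Lipschitz norm.
Two points with the same image are at distance $O(r)$, so they lie in one such chart and hence coincide.
Thus $\Xi$ is injective.

By \eqref{Eq_Cocycle}, the orbits $\gamma$ of $v$ are the graphs of the projections of the paths $q$ to $C$, and $\Xi$ maps $\pi^{-1}(\gamma)$ onto the cylinder $P$ in \eqref{Eq_Cylinder}.
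This cylinder is associative and of class $C^{2,\alpha}$, hence smooth.
Its volume per unit of $s$ is $\sA+O(r)$.
This proves (2).

Almost everywhere on $\R\times E$, $\Xi^*\psi=\frac12\omega\wedge\omega+O(r)$. This gives the bounds on $\rd s\wedge\sigma$.
Finally, $\psi$ vanishes on every quadruple of vectors three of which span an associative plane.
Hence $\Xi^*\psi$ vanishes on every quadruple containing a lift of $v$ and two vectors tangent to the fibre of $\pi$.
Therefore $i_v\sigma=0$, which proves (3).
\end{proof}

\section{Closed orbits}

After passing to a compact quotient, closed orbits of $v$ yield closed associatives.

\begin{situation}\label{Sit_Quotient}
In Situation~\ref{Sit_Ruled}, let $G<\sG$ be $L\Z$ for some $L>0$ in case (a), and a group acting freely on $\R^3$ as a lattice of translations in case (b).
Set
\[
  B:=(\R\times C)/G\quad\text{and}\quad W:=(\R\times E)/G.
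\]
Choose an identification $B=\R/\Z\times M$, with $M$ a closed surface, whose first projection $p$ satisfies $\rd p(\partial_s)>0$.
In case (a) take the obvious one, with $M=C$. In case (b) take a linear one, with $M=T^2$.
Let $\theta$ be so small that $\abs{v-\partial_s}\le\theta$ implies $\rd p(v)>0$, and that maps $\theta$--close to the inclusion of $\R\times E$ are homotopic to it along geodesics in $\R\times U$.
Let $\phi$ be $G$--invariant and as in Proposition~\ref{Prop_Reduction}.

The flow of $v/\rd p(v)$, starting on $\{0\}\times M$, defines an isotopy $(F_\tau)_{\tau\in[0,1]}$ of $M$ from the identity to the \textbf{return map} $F:=F_1$.
The \textbf{flux} $h(\phi)\in\rH_1(B,\R)$ is defined by
\[
  \Inner{[\beta],h(\phi)}:=\int_W\pi^*\beta\wedge\psi\quad\text{for closed }\beta\in\Omega^1(B).
\]
\end{situation}

Recall that the \textbf{rotation vector} $\rot\in\rH_1(M,\R)$ of an isotopy $(F_\tau)$, with respect to an $F$--invariant probability measure $\mu$, is defined by
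\[
  \Inner{[\beta],\rot}:=\int_M\Bigl(\int_{\tau\mapsto F_\tau(y)}\beta\Bigr)\rd\mu(y).
\]
The following identifies the flux with an asymptotic cycle in the sense of Schwartzman \cite{Sch}.

\begin{prop}\label{Prop_Flux}
In Situation~\ref{Sit_Quotient}, $F$ preserves a probability measure $\mu$ of full support and without atoms.
There is a $\lambda>0$ such that
\[
  h(\phi)=\lambda\bigl([\R/\Z]+\rot\bigr).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{Prop_Reduction}~(4), $v$ and $\sigma$ descend to $B$, and $\Xi$ descends to $W$.
Set $v_1:=v/\rd p(v)$ and $m:=\rd p\wedge\sigma$.
Since $i_v\sigma=0$, every $1$--form $\beta$ satisfies
\[
  \beta\wedge\sigma=\beta(v)\,\rd s\wedge\sigma=\beta(v_1)\,m.
\]
In particular, $m$ is a measure comparable to the volume of $B$.
If $f$ is a Lipschitz function on $B$, then
\[
  \int_B(v_1f)\,m=\int_B\rd f\wedge\sigma=\int_W\rd(\pi^*f)\wedge\Xi^*\psi=0.
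\]
The last equality uses $\rd\psi=0$ and Stokes' theorem, which extends to Lipschitz maps by smooth approximation.
The flow $\Theta_\tau$ of $v_1$ is bi-Lipschitz.
Applying the above to $f\circ\Theta_\tau$, with $f$ smooth, shows that $\int_Bf\circ\Theta_\tau\,m$ is independent of $\tau$.
Thus $m$ is invariant under the flow.

The flow identifies $B$ with the mapping torus of $F$ by a bi-Lipschitz homeomorphism.
Under this identification the invariant measure $m$ is $\lambda\,\rd\tau\otimes\mu$, with $\lambda>0$ and $\mu$ an $F$--invariant probability measure.
Since $m$ is comparable to volume, $\mu$ is comparable to area.

The map $\Xi$ is homotopic to the inclusion of $W$. For closed $\beta$, therefore,
\[
  \Inner{[\beta],h(\phi)}=\int_W\pi^*\beta\wedge\Xi^*\psi=\int_B\beta(v_1)\,m
  =\lambda\int_M\int_0^1\beta(v_1)(\Theta_\tau(0,y))\,\rd\tau\,\rd\mu(y).
\]
Evaluating this on $\beta=\rd p$ and on forms pulled back from $M$ proves the assertion.
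\end{proof}

Here is the required input from dynamics.

\begin{theorem}\label{Thm_Dynamics}
Let $M$ be a closed connected oriented surface and let $(F_\tau)$ be an isotopy from the identity to a homeomorphism $F$.
Suppose that $F$ preserves a probability measure of full support and without atoms.
\begin{enumerate}
\item \textup{(Le Calvez \cite{LeC}; see \cite[Proposition 1.1]{Pra})} If $M=T^2$ and $\rot\in\rH_1(M,\Q)$, then $F$ has finite order or has periodic points of unbounded minimal period.
\item \textup{(Matsumoto \cite{Mat})} If $M=T^2$ and $\rot=0$, then $F$ has at least three fixed points $y$ for which the loop $\tau\mapsto F_\tau(y)$ is contractible.
\item \textup{(Prasad \cite[Theorem B]{Pra}; independently, Guih\'eneuf, Le Calvez, and Passeggi \cite{GLP})} If $M$ has genus at least two and $\rot$ is a real multiple of a rational class, then $F$ is the identity or has periodic points of unbounded minimal period.
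\end{enumerate}
\end{theorem}

\begin{remark}\label{Rmk_Dynamics}
Parts (1) and (2) are usually stated for the measure of a smooth area form. The general case follows by conjugation, using the theorem of Oxtoby and Ulam \cite{OU}.
For diffeomorphisms, (1) goes back to Franks and Handel \cite{FH}.
In (3), $F=\id$ forces $\rot=0$: the loops $\tau\mapsto F_\tau(y)$ are then central in $\pi_1(M)$ and hence contractible.
\end{remark}

\section{Examples}

It remains to apply the above to closed $G_2$--manifolds, beginning with the generalised Kummer construction.

\begin{situation}\label{Sit_Kummer}
Let $Y_0$ be a closed flat $G_2$--orbifold with resolution data, and let $\star$ be a component of its singular set.
Let $\Sigma\subset X_\star$ be a $\hat\xi$--holomorphic sphere. One exists, for some $\hat\xi$, by Remark~\ref{Rmk_Spheres}.
Set
\[
  G_\Sigma:=\{g\in G_\star:R_g\hat\xi=\hat\xi,\ \rho(g)\Sigma=\Sigma\},\qquad
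  \Lambda:=\{g\in G_\Sigma:R_g=1\},\qquad
  d:=[G_\star:G_\Sigma].
\]
By Remark~\ref{Rmk_Spheres}, $d$ is finite, and so $\Lambda$ is a lattice in $\R^3$.
If $G_\Sigma=\Lambda$, set $n:=3$.
Otherwise let $n$ be the number of cone points of the orbifold $(\R^3/\R\hat\xi)/G_\Sigma$. This is $4$ if $G_\Sigma/\Lambda$ has order two, and $3$ if not.

This is case (b) of Situation~\ref{Sit_Ruled}.
By \eqref{Eq_Core}, for $t\ll1$ there is a local diffeomorphism
\begin{equation}\label{Eq_Cover}
  (\R\times U)/G_\Sigma^t\to Y_t
\end{equation}
whose fibres have at most $d$ elements.
For a torsion-free $G_2$--structure $\phi$ on $Y_t$, denote by $\phi^\sharp$ the pullback of $t^{-3}\phi$ to $\R\times U$.
Denote by $h(\phi)\in\Lambda\otimes\R=\R^3$ its flux with respect to $G=\Lambda^t$.
Call $\phi$ \textbf{resonant} if $h(\phi)$ is a real multiple of an element of $\Lambda$.
Call $\phi$ \textbf{symmetric} if $\phi^\sharp$ is preserved by an element of $\sG$ which normalises $\Lambda^t$ and has rotational part $R\ne1$.
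\end{situation}

\begin{theorem}\label{Thm_Kummer}
In Situation~\ref{Sit_Kummer} there are $\epsilon,T>0$ such that the following holds for every $t\in(0,T)$.
The set $\sU_t$ of torsion-free $G_2$--structures on $Y_t$ with $\Abs{\phi-\tilde\phi_t}_{C^0}<\epsilon$ contains $\phi_t$, and:
\begin{enumerate}
\item If $\phi\in\sU_t$ is resonant, then $(Y_t,\phi)$ contains infinitely many associative immersions of $S^1\times S^2$ with pairwise distinct images.
If $d=1$, then they are embedded and pairwise disjoint.
Either their images have unbounded volume, or they sweep out the image under \eqref{Eq_Cover} of a closed $5$--dimensional topological submanifold.
\item The resonant $G_2$--structures are $C^\infty$--dense in $\sU_t$.
\item If $\phi\in\sU_t$ is symmetric, then it is resonant and $\Lambda\cap\R\hat\xi=\Z\xi$ for a positive multiple $\xi$ of $\hat\xi$.
Moreover, at least $n/d$ of the associatives in \textup{(1)}, or finite covers of them, represent the homology class of $(\R\times\Sigma)/\Z\xi$ and have volume at most $2\sA\abs\xi t^2$.
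\end{enumerate}
If $G_\Sigma\ne\Lambda$, then every $\phi\in\sU_t$ is symmetric.
\end{theorem}

\begin{proof}
Choose a linear form $\ell$ on $\R^3$ with $\ell(\Lambda)=\Z$ and $\ell(\hat\xi)>0$, and choose $\lambda_0\in\Lambda$ with $\ell(\lambda_0)=1$.
If $\Lambda\cap\R\hat\xi$ is non-trivial, then arrange that $\lambda_0$ is its positive generator $\xi$.
The splitting $\Lambda=\Z\lambda_0\oplus(\Lambda\cap\ker\ell)$ identifies $B=\R^3/\Lambda^t$ with $\R/\Z\times T^2$, with $p=t\ell$.
The requirements on $\theta$ in Situation~\ref{Sit_Quotient} are independent of $t$.
Fix such a $\theta$ and take $\epsilon$ from Proposition~\ref{Prop_Reduction}.
By Theorem~\ref{Thm_Joyce}, $\phi_t\in\sU_t$ for $t\ll1$.

Let $\phi\in\sU_t$.
The $C^0$ norm of the difference of two $G_2$--structures is scale invariant, so $\Abs{\phi^\sharp-\phi_0}_{C^0}\le\epsilon$.
Since $G_\Sigma^t<\sG$ preserves $\phi^\sharp$, Proposition~\ref{Prop_Reduction} provides $G_\Sigma^t$--equivariant $v$ and $\Xi$.
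The same observation proves the final sentence of the theorem.

Every closed orbit $\gamma$ of $v$ in $\R^3/G_\Sigma^t$ gives a closed associative $P_\gamma:=\Xi(\pi^{-1}(\gamma))$ in $(\R\times U)/G_\Sigma^t$.
It is an oriented $S^2$--bundle over a circle and hence diffeomorphic to $S^1\times S^2$.
Since $\Xi$ is injective, the $P_\gamma$ are embedded and pairwise disjoint.
Under \eqref{Eq_Cover} at most $d$ of them have the same image, and the volume of the image is at least $t^3\vol(P_\gamma)/d$.
If $d=1$, then \eqref{Eq_Cover} is an embedding.

\medskip\noindent(1)
By Proposition~\ref{Prop_Flux}, $\phi$ is resonant if and only if $\rot$ is rational.
Apply Theorem~\ref{Thm_Dynamics}~(1).
If $F$ has finite order, then every orbit of $v$ in $B$ is closed, and the $P_\gamma$ fill the topological submanifold $\Xi((\R\times E)/G_\Sigma^t)$.
Otherwise $B$ contains arbitrarily long closed orbits, and so does its finite quotient $\R^3/G_\Sigma^t$.
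By Proposition~\ref{Prop_Reduction}~(2), the volumes of the $P_\gamma$ are then unbounded.
In either case there are infinitely many distinct images.

\medskip\noindent(2)
If $[\psi]\in\rH^4(Y_t,\Q)$, then $t^4h(\phi)\in\Lambda\otimes\Q$, and so $\phi$ is resonant.
Apply Proposition~\ref{Prop_Dense}.

\medskip\noindent(3)
The symmetry induces an orientation-preserving diffeomorphism of $W$ which preserves $\psi$ and acts on $\rH_1(B,\R)=\R^3$ by $R$.
Hence $Rh(\phi)=h(\phi)$.
Since $R$ is a non-trivial rotation about $\hat\xi$, this means $h(\phi)\in\R\hat\xi$.
Since $R$ preserves $\Lambda$, it has finite order, and summing the $R$--orbit of a lattice vector outside $\hat\xi^\perp$ shows that $\Lambda\cap\R\hat\xi\ne0$.
Thus $\phi$ is resonant, $\lambda_0=\xi$, and $\rot=0$.

It suffices to find $n$ orbits of $v$ in $\R^3$ which are invariant under $\xi$ and pairwise inequivalent under $G_\Sigma^t$.
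Indeed, modulo $\Z\xi$ each such orbit is homotopic to a straight circle.
The associative over it therefore represents the asserted class, and by Proposition~\ref{Prop_Reduction}~(2) its $\phi$--volume is at most $t^3\cdot2\sA t^{-1}\abs\xi$.

If $G_\Sigma=\Lambda$, then Theorem~\ref{Thm_Dynamics}~(2) provides three such orbits.

Otherwise, let $z\in\R^3/\R\hat\xi$ lie over a cone point.
Its stabiliser in $G_\Sigma^t$ acts freely and properly on a line, so it is infinite cyclic. It contains $\xi$, and it is generated by a screw motion $g$ with $R_g\ne1$.
Follow the flow of $v$ from the plane $\{s=0\}$ to its image under $g$, and then apply $g^{-1}$.
This defines a continuous self-map of the plane of the form $y\mapsto R_g^{-1}y+b(y)$ with $b$ bounded.
By Brouwer's theorem, $(1-R_g^{-1})^{-1}b$ has a fixed point. Hence there is a $g$--invariant orbit.
The stabiliser of this orbit is also infinite cyclic, so it commutes with $g$ and fixes $z$.
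Thus the orbit determines $z$, and distinct cone points give inequivalent orbits.
\end{proof}

\begin{example}
In \cite[Proposition 4.1]{DPW}, $\Sigma$ is $G_\star$--invariant and $\xi$ is central, so $d=1$.
That proposition is non-vacuous precisely if $G_\star\ne\Lambda$, and it then yields $n$ associatives.
Theorem~\ref{Thm_Kummer} applies to $\phi_t$ itself. It recovers this bound and gives infinitely many pairwise disjoint embedded associatives.

Likewise, the spheres used with $\hat\xi=i$ in \cite[Examples 4.3--4.6]{DPW} are preserved by a screw motion about that direction.
Hence all of these $G_2$--manifolds contain infinitely many closed associatives.
For the singular components $T^3/C_2^2$ in \cite[Example 4.5]{DPW}, $n=4$ and $d=2$, in agreement with the two associatives per component found there.
\end{example}

\begin{example}
In \cite[Proposition 4.8]{DPW}, again $d=1$, and a group of symmetries of $(Y_t,\phi_t)$ preserves $\Sigma$ and the line $\R\hat\xi$.
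It is assumed to fix no non-zero linear form on $\R^3/\R\hat\xi$.
A subgroup of $\mathrm O(2)$ without non-trivial rotations has at most two elements and does fix such a form.
Therefore the group contains a non-trivial rotation about $\hat\xi$, and $\phi_t$ is symmetric.
The three associatives found there are thus accompanied by infinitely many others.
This applies to the resolutions of Joyce's orbifold $T^7/C_2^3$ considered in \cite[Example 4.9]{DPW}.
\end{example}

\begin{example}
Resolve the same orbifold with arbitrary Eguchi--Hanson spaces.
There need not be any symmetry.
The direction $\hat\xi$ may also be irrational, in which case none of the model associatives $\R\times\Sigma$ closes up.
Nevertheless, by Theorem~\ref{Thm_Kummer}~(1) and (2), $\phi_t$ is a limit of torsion-free $G_2$--structures each of which admits infinitely many embedded associatives.
\end{example}

\begin{remark}
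Theorem~\ref{Thm_Kummer} does not decide between the two alternatives in (1), and it makes no claim about rigidity.
Without symmetry, it neither bounds the volumes nor decides whether $\phi_t$ itself is resonant.
\end{remark}

If $C$ has higher genus, then a return map of finite order can be ruled out.
Such curves occur in the twisted connected sum construction \cite{Kov,KL,CHNP}.
Its input is a matching pair of asymptotically cylindrical Calabi--Yau $3$--folds $Z_\pm$.
Its output is a closed $7$--manifold $Y$ with finite fundamental group and closed $G_2$--structures $\tilde\phi_T$.
For every compact subset $Z'\subset Z_+$ and $T\gg1$, $\tilde\phi_T$ restricts to $\phi_0$ on a copy of $S^1\times Z'$ in $Y$.
For $T\gg1$ there are torsion-free $G_2$--structures $\phi_T$ with $\Abs{\phi_T-\tilde\phi_T}_{C^0}\to0$ as $T\to\infty$ \cite[Theorem 5.34]{Kov}.
Since $\pi_1(Y)$ is finite, every torsion-free $G_2$--structure on $Y$ has holonomy $G_2$ \cite[Proposition 10.2.2]{Joy00}.

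\begin{theorem}\label{Thm_TCS}
Let $Y$ be a twisted connected sum such that $Z_+$ contains a holomorphic $\C P^1$--bundle $E$ over a closed connected curve $C$ of genus at least two.
For $T\gg1$, the $G_2$--structure $\phi_T$ has a neighbourhood $\sU$ in the space of torsion-free $G_2$--structures with the following property.
For every $\phi$ in a $C^\infty$--dense subset of $\sU$, $(Y,\phi)$ contains a sequence of pairwise disjoint embedded associatives, diffeomorphic to $S^1\times S^2$, whose volumes tend to infinity.
In particular, these represent infinitely many classes in $\rH_3(Y,\Z)$.
\end{theorem}

\begin{proof}
This is case (a) of Situation~\ref{Sit_Quotient}, with $B=S^1\times C$ and $W=S^1\times E\subset Y$.
Take $\epsilon$ from Proposition~\ref{Prop_Reduction}, and let $\sU$ consist of the torsion-free $\phi$ with $\Abs{\phi-\tilde\phi_T}_{C^0}<\epsilon$.
It contains $\phi_T$ for $T\gg1$.

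The flux is the image of $[\psi]$ under a linear map $h\colon\rH^4(Y,\R)\to\rH_1(B,\R)$ defined over $\Q$.
This map is surjective.
To see this, let $\gamma$ be an embedded loop in $B$ and let $x\in\rH^4(Y,\R)$ be Poincar\'e dual to $\pi^{-1}(\gamma)$.
The restriction of $x$ to $W$ is the product of the Euler class $e(NW)$ and the Poincar\'e dual of $\pi^{-1}(\gamma)$ in $W$.
Since $NW$ has degree $-2$ on the fibres of $\pi$,
\[
  \Inner{[\beta],h(x)}=\pm\int_{\pi^{-1}(\gamma)}\pi^*\beta\wedge e(NW)=\mp2\int_\gamma\beta.
\]
Thus $h(x)=\mp2[\gamma]$.

Consequently, the rational classes $x$ with $h(x)\notin\R[S^1]$ are dense in $\rH^4(Y,\R)$.
By Proposition~\ref{Prop_Dense}, $[\psi]$ is such a class for every $\phi$ in a dense subset of $\sU$.
For these $\phi$, Proposition~\ref{Prop_Flux} shows that $\rot$ is rational and non-zero.
By Theorem~\ref{Thm_Dynamics}~(3) and Remark~\ref{Rmk_Dynamics}, $F$ has periodic points whose minimal periods $k_j$ tend to infinity.

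By Proposition~\ref{Prop_Reduction}, the corresponding closed orbits give pairwise disjoint embedded associatives $P_j\cong S^1\times S^2$.
If $L$ denotes the length of $S^1$, then
\[
  \Inner{[\phi],[P_j]}=\vol(P_j)\ge\tfrac12\sA Lk_j\to\infty.\qedhere
\]
\end{proof}

\begin{example}
The building blocks of Kovalev and Lee \cite[\S4]{KL} satisfy the hypothesis.
Let $S$ be a $K3$ surface which is a double cover of $\C P^2$ branched over a smooth sextic $C$. This curve has genus ten.
Let $C_2$ act on $S\times\C P^1$ by the covering involution on $S$ and by $z\mapsto-z$ on $\C P^1$.
Blow up the singular curves of the quotient and remove a smooth fibre $S$.
The result is a simply connected asymptotically cylindrical Calabi--Yau $3$--fold, whose asymptotic K\"ahler class can be taken to be the degree two polarisation of $S$ \cite[Theorem 2.1, Proposition 4.1, Lemma 4.2]{KL}.
It contains two exceptional divisors, each a $\C P^1$--bundle over $C$.

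Two such blocks can be matched; cf.~\cite[\S5]{KL}.
Choose $h_+$ and $h_-$ of square $2$ in two different hyperbolic summands of the $K3$ lattice, and a very general real vector $k\perp h_\pm$ of square $2$.
The $K3$ surfaces $S_\pm$ with periods $h_\mp\pm ik$ have Picard lattices $\Z h_\pm$.
They are therefore double planes as above, and the triples $(h_\pm,h_\mp,\pm k)$ satisfy the matching condition \cite[Definition 2.3]{KL}.
The resulting manifold $Y$ is simply connected \cite[Theorem 2.5]{KL}.
By Theorem~\ref{Thm_TCS}, it carries metrics with holonomy $G_2$ for which connected embedded associatives represent infinitely many homology classes.
\end{example}

\begin{remark}
In Theorem~\ref{Thm_TCS} the return map has Lefschetz number $\chi(C)\ne0$.
Hence \emph{every} $\phi\in\sU$, including $\phi_T$, admits at least one embedded associative $S^1\times S^2$.
A similar use of the Euler characteristic was suggested for the resolutions of Joyce and Karigiannis in \cite[Remark 4.10]{DPW}. Those resolutions are not treated here.
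\end{remark}

\end{document}
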